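\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\oind}{\overline{\operatorname{ind}}}
\newcommand{\cs}{\operatorname{cs}}

\newtheorem{defn}{Definition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}

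\begin{document}

\title{Ohtsuki's Second Invariant as a Count of Flat Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express Ohtsuki's second invariant of an integral homology 3-sphere in terms of Casson's invariant and the Casson invariants for $SU(3)$ and $Sp(2)$, or for $SU(3)$ and $G_2$.
\end{abstract}

\maketitle

\section{Introduction}

Boden and Herald \cite{bh} constructed an $SU(3)$ analog $\la_{SU(3)}$ of Casson's invariant $\la$. They showed in \cite{bh2} that $\la_{SU(3)}-8\la^2$ is additive under connected sum, as one would expect of a finite type invariant of order 6. Rozansky and Witten \cite{rw} had predicted that the Casson invariant of a group of rank $r$ is of finite type of order $3r$ (see also \cite{ht}). However, Boden, Herald, Kirk and Klassen \cite{bhkk} proved that $\la_{SU(3)}$ is not of finite type.

We show that the Casson invariants of $SU(3)$, $Sp(2)$ and $G_2$ all fail to be of finite type in the same way, and we identify what is left when the failures cancel. Write the Ohtsuki series \cite{oh} of a homology sphere as
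$$1+6\la\,(q-1)+\la_2\,(q-1)^2+\cdots.$$

\begin{thm}\label{main}
For every oriented integral homology 3-sphere,
\begin{equation}\label{formula}
\begin{split}
\la_2+3\la&=12\,\la_{Sp(2)}-30\,\la_{SU(3)}+126\,\la^2\\
&=3\,\la_{G_2}-17\,\la_{SU(3)}+108\,\la^2 .
\end{split}
\end{equation}
\end{thm}

The invariants $\la$, $\la^2$ and $\la_2$ span, with the constants, all finite type invariants of order at most 6. Thus all of these are counts of flat connections. As far as we know, this was previously known only for the polynomials in $\la$. The theorem also shows that $\la_{G_2}$ is determined by the other invariants. Since $SU(2)\subset SU(3)\subset G_2$, it gives a new criterion for the existence of representations.

\begin{cor}
If $\la_2(Y)\neq0$, then $\pi_1Y$ has a nontrivial representation in $G_2$, and also in at least one of $SU(3)$ and $Sp(2)$.
\end{cor}

The main step is to show that suitable combinations of the invariants $\la_G$ vanish on the alternating sums defined by boundary links with four components. This is done in Propositions \ref{linking} and \ref{vanish}. The coefficients in (\ref{formula}) then come from two examples. The rest of this section describes the invariants and collects the facts we need about representation spaces.

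Throughout, $G$ is one of $SU(3)$, $Sp(2)$, $G_2$. We write $T$ for a maximal torus of its adjoint group and $w_G$ for the order of its Weyl group. The kernel of a positive root $\al$ is a circle $S_\al\subset T$. Its centralizer $L_\al\subset G$ has commutator subgroup $SU(2)_\al$. For $j\geq1$ let $V_{\al,j}\subset\fg\otimes{\mathbb C}$ be the subspace on which $S_\al$ has weight $j$. It is a representation of $SU(2)_\al$. Set
$$I_{\al,j}=\tfrac12\sum_{\fg_\be\subset V_{\al,j}}\langle\be,\al^\vee\rangle^2,\qquad
\ka_G=\sum_{\al,j}\frac{I_{\al,j}}{j},\qquad
\nu_G=\sum_{\al,j}\frac{\dim V_{\al,j}}{j}.$$
The irreducible representations $\mathbf1,\mathbf2,\mathbf3,\mathbf4$ of $SU(2)$ have $I=0,1,4,10$, and we obtain the following table.
$$\begin{array}{c|c|l|c|c}
G&w_G&(V_{\al,1},V_{\al,2},\ldots)&\ka_G&\nu_G\\ \hline
SU(3)&6&(\mathbf2)\text{ for 3 roots}&3&6\\
Sp(2)&8&(\mathbf2,\mathbf1)\text{ for 2 roots, }(\mathbf3)\text{ for 2 roots}&10&11\\
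G_2&12&(\mathbf2,\mathbf1,\mathbf2)\text{ for 3 roots, }(\mathbf4,\mathbf1)\text{ for 3 roots}&34&23
\end{array}$$

Let $\theta$ be the trivial connection. Choose the sign of the odd signature operator so that it extends the Hessian of the Chern--Simons functional. For a flat connection $\varrho$, let $\rho(\varrho;V)$ be the rho invariant \cite{aps} of this operator with coefficients in $V$. Let $\ep(\varrho)=\pm1$ be given by the parity of the Morse index of $\varrho$ relative to $\theta$, and let $Z_\varrho$ be the centralizer of $\varrho$ in the adjoint group. We define $\la_G$ in Section 2, and in Section 3 we check that it has the expected form.

\begin{prop}\label{nondeg}
Suppose $H^1(Y;\fg_\varrho)=0$ for all $\varrho:\pi_1Y\to G$. Then
\begin{equation}\label{rhoformula}
\la_G(Y)=\sum_\varrho\frac{\ep(\varrho)}{|Z_\varrho|}+\frac1{w_G}\sum_A\ep(A)\sum_{\al,j}\frac{\rho(A;V_{\al,j})}{j}.
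\end{equation}
The first sum is over the conjugacy classes with $Z_\varrho$ finite, and the second is over the classes of irreducible $SU(2)$ representations.
\end{prop}

The construction adapts ideas of Walker \cite{walker}, Boden and Herald \cite{bh}, Bai and Zhang \cite{bz}, and Bai \cite{bai}. We keep only the symmetry of $T$, so our count is a version of the degree of equivariant gradient maps \cite{geba}. Section 4 uses Casson's difference cycles \cite{am}. It was also suggested by the work of Cappell, Lee and Miller \cite{clm}, who related Casson's invariant to the action of the Torelli group on the homology of representation spaces.

Homology and cohomology have rational coefficients unless stated otherwise. Let $\Si$ be a compact oriented surface of genus $g\geq3$ with one boundary circle, and let $\TT$ be its Torelli group. Let $\Phi:G^{2g}=\Hom(\pi_1\Si,G)\to G$ be the boundary holonomy. Choose a smooth invariant function $n>0$ on $\fg\setminus0$, homogeneous of degree one and equal to $1$ on every coroot, and put $n(0)=0$. For small $r_0$, the {\it extended moduli space} is
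$$M=\Phi^{-1}(\exp\{n<r_0\}).$$
The following facts hold for $G$ and also for $SU(2)$.

The space $M$ has a symplectic form $\om$ for which conjugation has moment map $\mu=\log\Phi$ \cite{jeffrey,amm}. This form is preserved by the mapping class group. It is given by a single formula for all groups, in terms of the adjoint action and an invariant inner product.

Put $R=\mu^{-1}(0)$. Since $|\mu|^2$ is real analytic and proper near $R$, it has no small positive critical values. The sets $\{|\mu|<r\}$ for small $r$ have the same equivariant cohomology as $R$.

By \cite{ab} (see also \cite{btw}), the ring $H^*_G(R)$ is generated by the K\"unneth components of the characteristic classes of the universal bundle. So is $H^*_{SU(2)}(\Phi^{-1}(-1))$. In particular $\TT$ acts trivially on these rings. For $SU(2)$ it also follows that $H^1(M)=0$ and that $\om$ spans $H^2(M;\RR)$.

\section{The Intersection Count and Its Variation}

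A superscript $0$ marks objects attached to $SU(2)$, such as $M^0$, $\om^0$ and $T^0$. The group $\Ga=\Hom(\pi_1\Si,\{\pm1\})$ acts on $M^0$ by multiplication, and it commutes with $\TT$.

The fixed set $M^T$ consists of the representations into the maximal torus of $G$. The fixed set $M^\al$ of $S_\al$ consists of those into $L_\al$. The sets $M^\al\setminus M^T$ are disjoint, and points outside the $M^\al$ have finite stabilizer in $T$. The map $L_\al\to L_\al/SU(2)_\al\cong U(1)$ makes $M^\al$ a flat bundle over $U(1)^{2g}$ with holonomy in $\Ga$. This bundle is locally a symplectic product, and we identify its fiber over $1$ with $M^0$. On this fiber $\om$ is a positive multiple of $\om^0$, and $T$ acts through $T/S_\al=T^0$.

Let $\mu_T$ be the moment map of $T$, and define
\begin{align*}
X&=\{x\in\mu_T^{-1}(0)\mid x\text{ has finite stabilizer}\}/T,\\
F^\al&=\big(\mu_T^{-1}(0)\cap M^\al\setminus M^T\big)/T .
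\end{align*}
Then $X$ is a symplectic orbifold and $F^\al$ is a symplectic manifold. We write $F^0$ for the fiber of $F^\al$ over $1$. It is the analog of $X$ for $SU(2)$.

Let $Y=H_1\cup H_2$ be a Heegaard splitting of a homology sphere, with $\Si$ the complement of a disc in $\partial H_1$. The {\it handlebody Lagrangians} $\Hom(\pi_1H_i,G)\cong G^g$ intersect in $\Hom(\pi_1Y,G)$. Their only common point in $M^T$ is $\theta$, where they are transverse. We orient them so that $\theta$ is a positive intersection point. Put
$$P_i=\Hom(\pi_1H_i,U(1)),\qquad \Ga_i=\Hom(\pi_1H_i,\{\pm1\}).$$
The tori $P_1$ and $P_2$ meet transversely in the single point $1$, and $\Ga=\Ga_1\times\Ga_2$. If $B$ is a $\Ga_i$-invariant subset or chain in $M^0$ or $F^0$, we let $B^\al$ be the result of spreading it over $P_i$ by parallel transport.

\begin{defn}
An isotopy $\psi_t$ of $M$ generated by $T$-invariant Hamiltonians is {\bf admissible} if it fixes $M^T$ and $T_\theta M$ pointwise and acts on the fibers of every $M^\al$ by one and the same $T^0\times\Ga$-equivariant Hamiltonian isotopy of $M^0$. The latter is its {\bf core}. A Lagrangian $Q$ {\bf of the $i$th kind} is the image of $\Hom(\pi_1H_i,G)$ under a composition of admissible isotopies and elements of $\TT$. Its core $Q^0$ is the corresponding image of $\Hom(\pi_1H_i,SU(2))$.
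\end{defn}

Such a $Q$ is oriented, lies in $\mu_T^{-1}(0)$, and meets $M^\al$ in $(Q^0)^\al$. An invariant Hamiltonian on $M^0$ with compact support away from $M^T$ generates the core of an admissible isotopy for every $G$. To see this, rescale it on each $M^\al$ to match $\om$ and extend it invariantly. Whenever several groups are considered together, we use isotopies with a common core.

Let $Q_1,Q_2$ be of the first and second kind. Near a point $x\in Q_1\cap Q_2$ we can identify $M$ with $T^*Q_1$ so that $Q_2$ is the graph of the differential of a function. Let $\ep(x)$ be the intersection sign obtained after adding a small positive definite form to its Hessian. If $x\in M^\al$, the same sign is obtained from the cores. Indeed, the directions normal to $M^\al$ are complex, and those along $U(1)^{2g}$ are constant. We normalize intersection numbers in $X$ so that a transverse intersection at the orbit of $x$ counts $\ep(x)/|T_x|$.

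The normal bundle of $M^\al$ is a sum $N=\bigoplus_jN_j$ of complex bundles on which $S_\al$ has weight $j$. The Hessian of the moment map of $S_\al$ is a nondegenerate Hermitian form $q$ on $N$. Choose $T$-invariant orthogonal splittings $N_j=N_j^+\oplus N_j^-$ into definite subbundles. Along $Q\cap M^\al$, the normal bundle in $Q$ is the graph of a unitary map $U_Q=\bigoplus_jU_{Q,j}:N^+\to N^-$. Thus $\det U_{Q,j}$ is a section of
$$\LL_{\al,j}=\Hom(\det N_j^+,\det N_j^-).$$

In $M\setminus M^T$, replace each $M^\al$ by its normal sphere bundle. The moment map of $S_\al$, divided by the squared distance to $M^\al$, extends smoothly over the sphere bundle as $q$. Hence $X$ is the interior of an orbifold $\bar X$ whose boundary is the disjoint union of the bundles
$$\partial_\al\bar X=\{v\in N\setminus0\mid q(v)=0\}/(\RR_+\times T)\longrightarrow F^\al .$$
Each $Q$ gives a properly embedded suborbifold $\bar Q\subset\bar X$, whose boundary consists of the projectivized graphs of $U_Q$.

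\begin{lem}\label{curv}
There is a multiple $\Om$ of $\om^0$, independent of $G$, $\al$ and $j$, such that $\LL_{\al,j}|_{M^0}$ has an invariant unitary connection with Chern form $I_{\al,j}\Om$. This connection descends to $F^0$.
\end{lem}

\begin{proof}
At $x\in M^T$, the space $N_j$ is the orthogonal sum of the spaces $\fg_\be^{2g}$ over the roots $\be$ of $V_{\al,j}$. Up to a positive factor, the form $q$ on such a summand depends only on $\be(x)\in U(1)^{2g}$. So there is a class $c\in H^2(U(1)^{2g})$, independent of $G$, with $c_1(\LL_{\al,j})|_{M^T}=\sum_\be\be^*c$. On the diagonal torus $U(1)^{2g}\subset M^0$, the root $\be$ is the $\langle\be,\al^\vee\rangle$th power map. Therefore $c_1(\LL_{\al,j})$ restricts to $2I_{\al,j}c$ there. Since $\om^0$ spans $H^2(M^0;\RR)$ and is nonzero on this torus, we get $c_1(\LL_{\al,j})=I_{\al,j}[\Om]$. Averaging produces the connection.

The vertical part of the infinitesimal action of $T^0$ is a multiple of $\mu_{T^0}$ plus a constant. The constant is the weight on the fiber at $\theta$. This weight is zero, because $U_Q$ is an equivariant isomorphism at $\theta$. So the orbits in $\mu_{T^0}^{-1}(0)$ are horizontal.
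\end{proof}

Write $U_i$ for $U_{Q_i}$. We call $(Q_1,Q_2)$ {\it regular} if the cores meet transversely in $F^0$ and $U_1-U_2$ is invertible at each intersection point $p\in F^0$, for every $\al$. There are then finitely many points $p$. Moreover $\bar Q_1\cap\bar Q_2$ is compact and misses $\partial\bar X$, so $\bar Q_1\cdot\bar Q_2\in\QQ$ is defined.

Any pair can be made regular by a small admissible isotopy. The stabilizer in $T^0\times\Ga$ of a point of $Q_i^0$ projects into $\Ga_i$. So this group acts freely at the points of $Q_1^0\cap Q_2^0$ other than $\theta$, and invariant Hamiltonians suffice to make the cores transverse. Hamiltonians quadratic in the directions normal to $M^\al$ then adjust $U_2$.

A {\it capping} of $p$ is a 2-chain $u$ in $M^0$ whose boundary runs from $\theta$ to $p$ in $Q_1^0$ and back in $Q_2^0$. Trivialize $\LL_{\al,j}$ along $\partial u$ by $\det U_{1,j}$ on the first path and by $\det(-U_{2,j})$ on the second. At the two corners, interpolate by
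\begin{equation}\label{corner}
\det\big((1-s)U_{1,j}-sU_{2,j}\big),\qquad0\le s\le1,
\end{equation}
which does not vanish. Let $m_{\al,j}(u)$ be the relative Chern number, that is, the Maslov index of $u$ in $N_j$. Define
\begin{equation}\label{ind}
\ind_{\al,j}(p)=m_{\al,j}(u)-I_{\al,j}\,\Om(u),
\end{equation}
where $\Om(u)=\int_u\Om$. By Gauss--Bonnet, this is the total winding of the trivialization relative to the connection of Lemma \ref{curv}. It is independent of $u$, because the connection is flat on the simply connected manifolds $Q_i^0$. It is also independent of the splittings. Changing the sign of $q$ changes the sign of $\ind_{\al,j}$. We fix this sign so that $\ind_{\al,j}$ increases by one when a complex eigenvalue of the Hessian in weight $j$ becomes negative.

For a regular pair, set
\begin{equation}\label{count}
a_G(Q_1,Q_2)=\bar Q_1\cdot\bar Q_2-\sum_p\ep(p)\sum_{\al,j}\frac{\ind_{\al,j}(p)}{j}.
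\end{equation}
This does not change if an element of $\TT$ or an admissible isotopy is applied to both Lagrangians.

\begin{prop}\label{vary}
Suppose $\psi_t$ is admissible and the pairs $(Q_1,Q_2)$ and $(Q_1,\psi_1Q_2)$ are regular. Then
$$a_G(Q_1,\psi_1Q_2)-a_G(Q_1,Q_2)=\ka_G\,\xi,$$
where $\xi$ can be computed from the cores alone.
\end{prop}

\begin{proof}
Perturb the isotopy relative to its ends so that the intersection points $(p,t)$ of the cores form a transversely cut out compact 1-manifold $\Theta\subset F^0\times[0,1]$. Orient $\Theta$ by $\ep(p)\,dt$. Carrying a capping along $\Theta$ gives a multivalued function $\Om(u)$ whose differential is well defined. Put $\xi=\int_\Theta d\,\Om(u)$.

The traces of $\bar Q_1$ and $\psi_t\bar Q_2$ in $\bar X\times[0,1]$ have compact intersection. So the change in $\bar Q_1\cdot\bar Q_2$ is, up to sign, the intersection number of their boundaries in $\partial\bar X\times[0,1]$. These boundaries meet only over $\Theta$, in the kernel of $U_1-U_2$. The number is unaffected by a homotopy of $U_2$ along $\Theta$ relative to $\partial\Theta$. We may therefore assume that $U_1-U_2$ is singular at finitely many points. We may also assume that at each of them $t$ is a local coordinate on $\Theta$, and that a single eigenvalue of some $U_{1,j}^{-1}U_{2,j}$ passes transversely through $1$. Such a point gives one transverse intersection, with isotropy of order $j$. It contributes $1/j$ times the jump of $\ep(p)\ind_{\al,j}(p)$, up to a universal sign.

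To find the sign, let $Q_2$ be generated locally by the function
\begin{equation}\label{model}
-t|z|^2+|z|^4,
\end{equation}
plus a nondegenerate function of the remaining variables, where $z$ is a complex coordinate of weight $j$. As $t$ becomes positive, $\ind_{\al,j}(p)$ increases by one. At the same time an orbit appears, with sign $\ep(p)$ and stabilizer of order $j$. So the sign is positive, and the jumps cancel in (\ref{count}).

Between jumps $m_{\al,j}(u)$ is constant, so $d\ind_{\al,j}=-I_{\al,j}\,d\,\Om(u)$. Summing over $\al$ and $j$ gives $\ka_G\xi$.
\end{proof}

Now let $Q_1,Q_2$ be the handlebody Lagrangians, and let $\psi_t$ be a $C^1$-small admissible isotopy with $(Q_1,\psi_1Q_2)$ regular. Each intersection point $p$ of the cores is close to some $\hat p\in Q_1^0\cap Q_2^0$. A capping $\hat u$ of $\hat p$ determines a nearby capping $u$ of $p$. Put $\delta(p)=\Om(u)-\Om(\hat u)$. This is well defined. Indeed, nearby points of the real algebraic set $Q_1^0\cap Q_2^0$ are joined within it by short piecewise smooth paths, and $\Om(\hat u)$ is constant along these. We define
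\begin{equation}\label{def}
\la_G(Y)=\frac1{w_G}\Big(a_G(Q_1,\psi_1Q_2)-\ka_G\sum_p\ep(p)\,\delta(p)\Big).
\end{equation}

\begin{prop}\label{invariance}
The number $\la_G(Y)$ is an invariant of $Y$, and $\la_G(-Y)=\la_G(Y)$. It vanishes if $\pi_1Y$ has no nontrivial representation in $G$.
\end{prop}

\begin{proof}
For a small isotopy between two small perturbations, $d\,\Om(u)=d\delta$ along $\Theta$. So $\xi$ equals the change in $\sum\ep(p)\delta(p)$, and (\ref{def}) is independent of $\psi$.

By the Reidemeister--Singer theorem, it remains to check stabilization. This replaces $M$ by some $M_+\subset G^{2g}\times G\times G$, and the Lagrangians by $Q_1\times G\times1$ and $Q_2\times1\times G$. The submanifold $M\times1\times G$ is coisotropic, with reduction $M$. Choose the Hamiltonian of $\psi$ with compact support away from $M^T$, and pull it back to this submanifold. Extend it first over $M_+^0$, invariantly under $T^0$ and the enlarged group $\Ga$. Then extend it over each $M_+^\al$, and finally over $M_+$. The resulting isotopy is admissible, and it moves the second Lagrangian to $\psi_1Q_2\times1\times G$.

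The new intersection is $(Q_1\cap\psi_1Q_2)\times1\times1$. It lies in the symplectic submanifold $M\times1\times1$, whose symplectic normal bundle is the trivial bundle $\fg\oplus\fg$. The two Lagrangians contribute the two summands. So all signs, Maslov indices and areas are unchanged.

Reversing the orientation of $Y$ negates $\om$, and hence negates the local generating functions. This multiplies $\ep(x)$ by $(-1)^d$, where $d=\dim T_xQ_1\cap T_xQ_2$. Thus $\bar Q_1\cdot\bar Q_2$ is unchanged, while each $\ep(p)$ changes sign. The bundles $N^\pm$ are interchanged, so $\ind_{\al,j}$ and $\delta$ change sign as well. Hence (\ref{def}) is unchanged. The last claim is clear.
\end{proof}

\section{Clean Components}

Here we evaluate $\la_G$ when the representation variety is smooth. The method follows the treatment of nondegenerate critical submanifolds in \cite{bh2}.

Suppose $Q_1,Q_2$ are the handlebody Lagrangians, or small admissible perturbations of them, and that they meet cleanly. Let $C\neq\{\theta\}$ be a component of $Q_1\cap Q_2$, and let $C^*\subset C$ be the set of points with finite stabilizer. The sign $\ep$ has a constant value $\ep(C)$ on $C$. On a component $C'$ of $C\cap M^\al$, add a small positive or negative definite form to the Hessian in the directions of $N$. Let $\oind_{\al,j}(C')$ be the average of the two resulting values of (\ref{ind}).

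\begin{prop}\label{clean}
There are regular pairs converging to $(Q_1,Q_2)$, with a fixed number of points $p$, along which $a_G$ converges to a sum of contributions from the components $C\neq\{\theta\}$.
\begin{enumerate}
\item[(i)] If $\dim C$ is even, its contribution is $\ep(C)\,\chi_c(C^*/T)$, where $\chi_c$ is the orbifold Euler characteristic with compact supports.
\item[(ii)] If $\dim C$ is odd, its contribution is
$$-\ep(C)\sum_\al\sum_{C'\subset C\cap M^\al}\chi(C'/T)\sum_j\frac{\oind_{\al,j}(C')}{j}.$$
\end{enumerate}
For the handlebody Lagrangians, the total is $w_G\la_G(Y)$.
\end{prop}

\begin{proof}
Choose a Hamiltonian $h$ generating an admissible isotopy, such that the critical set of $h|_C$ consists of nondegenerate $T$-orbits. One does this first on the core and then generically elsewhere. Perturb the generating function of $Q_2$ by $th$ for small $t>0$. The intersection orbits near $C$ then correspond to the critical orbits of $h|_C$. An orbit of Morse index $k$ has sign $(-1)^k\ep(C)$. At an orbit in $C'$, the perturbation raises $\ind_{\al,j}$ by the complex index of $h|_C$ in weight $j$. By Proposition \ref{vary}, applied near $C$, the limit as $t\to0$ does not depend on $h$. Also $\delta(p)\to0$ in the handlebody case.

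If $\dim C$ is even, take $h$ positive definite in the directions normal to each $C'$. Then $\ind_{\al,j}$ has the same limit at all critical orbits in $C'$. These contribute zero in total, because $C'/T$ is a closed manifold of odd dimension. The critical orbits in $C^*$ give $\ep(C)\chi_c(C^*/T)$ by Morse theory.

If $\dim C$ is odd, average the results for $h$ and $-h$. The orbits in $C^*$ cancel. Those in $C'$ keep their signs, and their indices average to $\oind_{\al,j}(C')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nondeg}]
The intersection is clean, and its components are the $G$-orbits. An orbit with $Z_\varrho$ finite has even dimension and contributes $\ep(\varrho)w_G/|Z_\varrho|$. Every other nontrivial orbit has a stabilizer of rank one, and so has odd dimension. The components $C'$ in $M^\al$ are the conjugacy classes of irreducible $SU(2)$ representations $A$, and $C'/T=S^2$.

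Bai \cite[Theorem 1.1]{bai} proves that the equivariant Maslov index of a disc equals the equivariant spectral flow along the associated path of connections. In particular our signs agree with those in the introduction. By \cite{aps}, the Morse index relative to $\theta$ of the $V$-part of the Hessian at $\varrho$ is
\begin{equation}\label{morse}
-\tfrac12\rho(\varrho;V)-\tfrac12(\dim V-\dim V^\varrho)+2\cs(\varrho;V).
\end{equation}
Here $\cs(\varrho;V)$ is the Chern--Simons invariant of the associated complex bundle, normalized to have period one. For $V=V_{\al,j}$, the orbit of $A$ supplies $\dim V-\dim V^A$ zero modes. Counting half of them cancels the middle term, so
$$\oind_{\al,j}=-\tfrac12\rho(A;V_{\al,j})+I_{\al,j}\big(2\cs(A)-\Om(u)\big).$$
The last term vanishes, by the identification of symplectic area with the Chern--Simons invariant in \cite{bai}. (It would cancel from (\ref{formula}) in any case.) Proposition \ref{clean} now gives (\ref{rhoformula}).
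\end{proof}

\noindent{\it Remark.} In $SU(3)$ the group $L_\al$ is its own normalizer. So an $SU(2)\times\Ga$-invariant Hamiltonian supported among the irreducibles of $M^0$ extends to an $SU(3)$-invariant one. We can therefore make all intersection orbits nondegenerate by an $SU(3)$-equivariant admissible isotopy. Proposition \ref{clean} then turns (\ref{def}) into
$$\la_{SU(3)}=\sum_\varrho\ep(\varrho)-\sum_A\ep(A)\big(m(u)-\Om(\hat u)+1\big),$$
where $m(u)$ treats zero modes as positive. This is Bai's formula \cite[Theorem 1.2]{bai} for the Boden--Herald invariant. Conventions for spectral flow vary in the literature. We stress that the relative sign of the two sums is forced by (\ref{model}), and values quoted from other sources should be checked against it.

\medskip
The next lemma is all we need about connected sums. For $SU(3)$ it agrees with the formula of \cite{bh2}, where Casson's invariant is normalized as $2\la$.

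\begin{lem}\label{sum}
If $Y_1$ and $Y_2$ satisfy the hypothesis of Proposition \ref{nondeg}, then
$$\la_G(Y_1\#Y_2)=\la_G(Y_1)+\la_G(Y_2)+\frac{16\,\nu_G}{w_G}\,\la(Y_1)\la(Y_2).$$
\end{lem}

\begin{proof}
Use the connected sum of two Heegaard splittings. The Lagrangians are products, and they meet cleanly in the products $C_1\times C_2$ of orbits. As in the stabilization argument, the components $C_1\times\theta$ and $\theta\times C_2$ give the first two terms.

Along the intersection, $\om$ differs from the product form by a multiple of $\langle d\mu_1\wedge d\mu_2\rangle$ \cite{amm}. Every form on the segment joining these two is nondegenerate. Indeed, a vector in its kernel is tangent to the $G\times G$-orbit, hence is killed by $d\mu_1$ and $d\mu_2$, and hence is zero. All these forms vanish on both Lagrangians. It follows that $\ep(C_1\times C_2)=\ep(C_1)\ep(C_2)$.

Suppose both orbits are nontrivial. If $C_1\times C_2$ meets some $M^\al$, then both factors have odd dimension. So products of odd dimension contribute nothing. For the others, project $(C_1\times C_2)^*/T$ to $C_1/T\times C_2/T$. The fiber over $(x_1,x_2)$ is the torus $T/T_{x_1}T_{x_2}$. It has Euler characteristic zero unless $T_{x_1}=S_\al$ and $T_{x_2}=S_\be$ with $\al\neq\be$. In that case it is a point with isotropy $S_\al\cap S_\be$. We have $\sum_{\al\ne\be}|S_\al\cap S_\be|^{-1}=\nu_G$. Finally, for each $\al$,
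$$\sum_{C_i\neq\theta}\ep(C_i)\,\chi\big((C_i\cap M^\al)/T\big)=2\sum_A\ep(A)=\pm4\la(Y_i),$$
with a universal sign \cite{taubes}.
\end{proof}

\begin{lem}\label{poincare}
The Poincar\'e sphere $P$ has
$$\la_{SU(3)}(P)=\tfrac{31}{6},\qquad\la_{Sp(2)}(P)=\tfrac{71}{12},\qquad\la_{G_2}(P)=\tfrac{131}{18}.$$
\end{lem}

\begin{proof}
The group $\Pi=\pi_1P\subset SU(2)$ is finite of order 120, so Proposition \ref{nondeg} applies. Its two irreducible $SU(2)$ representations are the inclusion $\mathbf2$ and its Galois conjugate $\mathbf2'$. Let $\mathbf3,\mathbf3'$ be their symmetric squares. Let $\mathbf4$ and $\mathbf5$ be their third and fourth symmetric powers, which are the same for both. Let $\mathbf4'=\mathbf2\otimes\mathbf2'$, and let $\mathbf6$ be the remaining nontrivial irreducible representation. Put
$$x_V=\frac1{120}\sum_{\gamma\neq1}\frac{\dim V-\chi_V(\gamma)}{2-\chi_{\mathbf2}(\gamma)}.$$
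For one orientation of $P$, the cotangent formula of \cite{aps} for space forms gives $\rho(V)=\dim V-4x_V$ for nontrivial irreducible $V$. The numbers $x_V$ satisfy $x_{\mathbf1}=0$ and
$$2x_V-x_{V\otimes\mathbf2}=\tfrac1{120}\dim V-\dim V^\Pi.$$
Solving along the affine $E_8$ diagram, we find
$$\begin{array}{c|cccccccc}
V&\mathbf2&\mathbf3&\mathbf4&\mathbf5&\mathbf6&\mathbf3'&\mathbf4'&\mathbf2'\\ \hline
120\,x_V&119&236&350&460&565&284&380&191
\end{array}$$

By (\ref{morse}), the Morse index for $V$ is $2(x_V+\cs V)-\dim V$. This is an integer, so $\cs V\equiv-x_V$ modulo $\frac12$ for $V=\mathbf2,\mathbf2'$. We also have
$$\cs\mathbf3=4\cs\mathbf2,\quad\cs\mathbf3'=4\cs\mathbf2',\quad\cs\mathbf5=20\cs\mathbf2,\quad\cs\mathbf4'=2\cs\mathbf2+2\cs\mathbf2'.$$
The table shows that $x_V+\cs V\in\ZZ$ for these four real representations. Their Morse indices are therefore congruent to their dimensions modulo 2. In particular $\ep(A)=-1$ for both classes $A$. Consequently
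$$\sum_A\ep(A)\rho(A;V)=\tfrac{19}3,\ \tfrac{34}3,\ \tfrac{46}3\qquad\text{for }V=\mathbf2,\ \mathbf3,\ \mathbf4 .$$

We now list the classes with $Z_\varrho$ finite. For $SU(3)$ they are $\mathbf3$ and $\mathbf3'$, each with $Z_\varrho$ trivial. For $Sp(2)$, whose adjoint group is $SO(5)$, they are $\mathbf5$ and $\mathbf4'\oplus\mathbf1$, with $|Z_\varrho|=1$ and $2$.

For $G_2$, suppose first that $\varrho$ fixes a nonzero vector in $\RR^7$. Then it lies in $SU(3)$ and is irreducible there. This gives two classes, each with centralizer $\ZZ_3\rtimes\ZZ_2$. Otherwise $\RR^7$ is a sum of irreducible real representations of dimensions 3 and 4. By Schur's lemma the 3-plane is closed under the cross product, so $\varrho$ lies in $SO(4)$. Then $\RR^7=S^2A\oplus(A\otimes B)$ for two $SU(2)$ representations $A,B$. Our assumptions force $\{A,B\}=\{\mathbf2,\mathbf2'\}$. This gives two classes, each with centralizer $\ZZ_2$.

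In every case the center of $\Pi$ acts trivially on $\fg$, so $\fg$ is a sum of copies of $\mathbf3,\mathbf3',\mathbf4',\mathbf5$. Hence $\ep(\varrho)=(-1)^{\dim G}=1$. Formula (\ref{rhoformula}) becomes
\begin{align*}
\la_{SU(3)}&=2+\tfrac12\cdot\tfrac{19}3,\\
\la_{Sp(2)}&=\tfrac32+\tfrac14\cdot\tfrac{19}3+\tfrac14\cdot\tfrac{34}3,\\
\la_{G_2}&=\tfrac43+\tfrac13\cdot\tfrac{19}3+\tfrac14\cdot\tfrac{46}3.\qedhere
\end{align*}
\end{proof}

\section{Boundary Links}

Fix real numbers $n_G$ with $\sum_Gn_G\ka_G=0$, and put $\La=\sum_Gn_Gw_G\la_G$. The terms $\delta(p)$ cancel from $\La$. By Proposition \ref{vary}, $\La(Y)$ equals $\sum_Gn_Ga_G$ evaluated on any regular pairs obtained from the handlebody Lagrangians by admissible isotopies with common cores. The isotopies need not be small. This freedom allows us to study $\La$ homologically.

Let $J$ be the augmentation ideal of $\QQ[\TT]$, and let $H^{BM}_*$ denote Borel--Moore homology.

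\begin{lem}\label{torelli}
Let $Q$ be a handlebody Lagrangian. Then $J^3$ annihilates its class in $H_*^{BM}(X)$, and $J^2$ annihilates the class of $Q^0$ in $H_*^{BM}(F^0)$.
\end{lem}

\begin{proof}
We prove both statements together, letting $G$ have rank $k=1$ or $2$. Let $M^*\subset M$ be the set of points with finite stabilizer in $T$. Restriction, the Thom isomorphism and Poincar\'e duality give a $\TT$-equivariant map
$$H_G^*(M,M\setminus R)\longrightarrow H_T^*\big(M^*,M^*\setminus\mu_T^{-1}(0)\big)\cong H_*^{BM}(X).$$
It takes the equivariant Thom class of $Q$ to the class in question. So it is enough to show that $J^{k+1}$ annihilates the first group.

By excision we may replace $M$ by $M_r=\{|\mu|<r\}$ for small $r$. We know that $J$ annihilates $H_G^*(M_r)$. By the exact sequence of the pair, it suffices to show that $J^k$ annihilates $H_G^*(M_r\setminus R)=H_G^*(Z)$, where $Z=\{|\mu|=r/8\}$.

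Let $\OO$ be an adjoint orbit in the sphere of radius $r/8$. On $M_r\times\OO$, the map $(x,\eta)\mapsto\mu(x)-\eta$ is a moment map, and the set where its norm is at most $r/2$ is compact. By Kirwan's equivariant Morse theory for the norm square \cite{kirwan}, the equivariant cohomology of this set surjects onto that of the zero level $\mu^{-1}(\OO)$. The surjection factors through
$$H_G^*(M_{r/4}\times\OO)=H_G^*(R)\otimes_{H_G^*(pt)}H_G^*(\OO).$$
Hence $\TT$ acts trivially on $H_G^*(\mu^{-1}(\OO))$.

The orbits $\OO$ are parameterized by a simplex of dimension $k-1$. Consider the Leray spectral sequence in equivariant cohomology for the proper map from $Z$ to this simplex. The group $\TT$ acts trivially on the stalks of the direct image sheaves, and so on the $E_2$ term. This term has at most $k$ nonzero columns. Therefore $J^k$ annihilates $H_G^*(Z)$.
\end{proof}

Next we interpret the correction term in (\ref{count}) as an intersection number. Attach to $\bar X$, along $\partial_\al\bar X$, the bundle
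$$E_\al=\{v\in N\setminus0\mid q(v)\geq0\}/(\RR_+\times T)\longrightarrow F^\al .$$
In terms of a splitting, $E_\al$ is the disc bundle of $N^-$ over the bundle $\PP(N^+)$ of weighted projective spaces. The result $\widetilde X=\bar X\cup\bigcup_\al E_\al$ is an oriented orbifold without boundary, and $\TT$ acts on it.

Let $v$ be a formal linear combination of Lagrangians of the $i$th kind. It defines a locally finite chain $\bar v$ in $\bar X$ and a locally finite cycle $v^0$ in $F^0$. Call $v$ {\it compact} if it is a combination of differences of Lagrangians that coincide near $M^T$. A {\it filling} of $v$ is a $\Ga_i$-invariant, locally finite rational chain $W$ in $F^0$ with $\partial W=v^0$. Any chain with this boundary can be averaged to give a filling.

Attach a collar $\partial W^\al\times[0,1]$ to $W^\al$. Over the resulting chain, define $U:N^+\to N^-$ to be zero on $W^\al$ and $sU_Q$ on the collar, where $s\in[0,1]$. The projectivized graphs of $U$ sweep out a chain $C_\al$ in $E_\al$. We orient it so that
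$$z(v,W)=\bar v+\sum_\al C_\al$$
is a cycle in $\widetilde X$. It is a compact cycle if $v$ and $W$ are compact. The graphs of the $S_\al$-equivariant contractions $N^+\to N^-$ are exactly the maximal invariant subspaces on which $q\geq0$, and these form a contractible space. So the homology class of $z(v,W)$ does not depend on the splitting, and it is natural under $\TT$. We extend $a_G$ bilinearly.

\begin{prop}\label{linking}
Let $v_1,v_2$ be of the first and second kind, with all pairs of terms regular. Let $W_1,W_2$ be fillings, and suppose $v_2$ and $W_2$ are compact. Then
$$z(v_1,W_1)\cdot z(v_2,W_2)=a_G(v_1,v_2)-\ka_G\,\xi,$$
where $\xi$ can be computed from the cores and the fillings alone.
\end{prop}

\begin{proof}
Perturb $W_1$ and $W_2$ relative to their boundaries, so that each is in general position with respect to all $\Ga$-translates of the other and of the cores of the other kind. Then average them again. The homology classes of the cycles $z$ do not change. The intersection $D=W_1\cap W_2$ is a compact 2-chain. Its boundary consists of edges in $v_1^0\cap W_2$ and in $W_1\cap v_2^0$, and these meet at the points $p$. Orient $D$ so that the edges of the first type have boundary $\sum\ep(p)p$. Here and below, sums over $p$ are weighted by the coefficients of $v_1$ and $v_2$. Note that $\sum\ep(p)=0$. Put $\xi=\Om(D)$.

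By regularity the two cycles do not meet on $\partial\bar X$. Their intersection number is thus $\bar v_1\cdot\bar v_2$ plus a contribution from each $E_\al$.

Since $P_1$ and $P_2$ meet transversely at $1$, we have $W_1^\al\cap W_2^\al=D$. The fiber product of the two collared chains is $D$ with collars attached. Over it, the contribution of $E_\al$ is the number of zeros of $U_1-U_2$, regarded as a section of $N^-$ over $\PP(N^+)$. This section does not vanish over the boundary. After a generic perturbation of $U_1-U_2$ among equivariant linear maps, relative to the boundary, its zeros correspond to simple zeros of the sections $\det(U_{1,j}-U_{2,j})$. Each is transverse and has isotropy of order $j$. So the contribution is
\begin{equation}\label{excess}
\pm\sum_j\frac{m_{\al,j}(D)}{j},
\end{equation}
where $m_{\al,j}(D)$ is the Chern number of $\LL_{\al,j}$ relative to $\det(U_{1,j}-U_{2,j})$ on the boundary. This boundary section is $\det U_{1,j}$ on edges of the first type and $\det(-U_{2,j})$ on edges of the second. Over each corner it follows the path (\ref{corner}), up to a positive factor.

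The sign in (\ref{excess}) depends only on orientation conventions, so we can read it from the model (\ref{model}) placed at a corner $p$. As $t$ becomes positive, the intersection number in $\widetilde X$ is unchanged. The number $\bar v_1\cdot\bar v_2$ increases by $\ep(p)/j$, and $m_{\al,j}(D)$ increases by $\ep(p)$. Hence the sign is negative.

We compute $m_{\al,j}(D)$ by Gauss--Bonnet. For $x\in Q^0$, let $\vartheta_Q(x)$ be the winding of $\det U_{Q,j}$ along a path from $\theta$ to $x$ in $Q^0$. This function descends to $F^0$. Let $\gamma(p)$ be the winding of (\ref{corner}) at $p$. Then
$$\ind_{\al,j}(p)=\vartheta_{Q_1}(p)+\gamma(p)-\vartheta_{Q_2}(p)-\gamma(\theta),$$
and $\gamma(\theta)$ is the same for all pairs. The winding along an edge in $Q^0$ is the change in $\vartheta_Q$. If two Lagrangians coincide near $M^T$, then so do their functions $\vartheta$, because $Q^0\cap M^T$ is connected. So when we cut off the individual chains $W_1\cap Q_2^0$ near $M^T$, the resulting end terms cancel. Using $\sum\ep(p)=0$, we conclude that the total winding along $\partial D$ is $\sum\ep(p)\ind_{\al,j}(p)$. By Lemma \ref{curv},
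$$m_{\al,j}(D)=\sum_p\ep(p)\ind_{\al,j}(p)+I_{\al,j}\,\xi .$$
Substituting in (\ref{excess}) and summing over $\al$ proves the proposition.
\end{proof}

Let $Q_1,Q_2$ be the handlebody Lagrangians of $Y$. For $\phi\in\TT$, let $Y_\phi$ be the reglued homology sphere whose Lagrangians are $Q_1$ and $\phi Q_2$. Extend $\phi\mapsto\La(Y_\phi)$ linearly to $\QQ[\TT]$.

\begin{prop}\label{vanish}
Suppose $\Si$ is a boundary connected sum $\Si'\natural\Si''$. Let $\tau$ be a positive or negative Dehn twist about $\partial\Si'$, and let $\phi_1,\ldots,\phi_6$ lie in the Torelli group $\TT''$ of $\Si''$. Then $\La$ vanishes on
$$(\phi_6-1)\cdots(\phi_1-1)(\tau-1).$$
\end{prop}

\begin{proof}
We may assume that both surfaces have positive genus. Write points of $M$ as $(x',x'')$, with boundary holonomies $\Phi'$ and $\Phi''$. Let $J''$ be the augmentation ideal of $\QQ[\TT'']$.

\smallskip
{\it Step 1: cutting off the twist.} The twist conjugates $x'$ by $(\Phi')^{\pm1}$ and fixes $x''$. For a class function $f$ on $G$, the Hamiltonian flow of $f\circ\Phi'$ conjugates $x'$ by $\exp(\pm t\nabla f(\Phi'))$ and fixes $x''$ \cite{goldman,amm}. Take $f(\exp\eta)=\pm\frac12|\eta|^2\,b(n(\eta))$, extended by zero, where $b$ is a bump function with small support that equals $1$ near $0$. The resulting flows $\psi_t$ are admissible and have a common core. With the appropriate sign, $\si=\psi_1^{-1}\tau$ is the identity wherever $\Phi'$ is close to $1$, and in particular near $M^T$. We may compute $\La$ with $\si$ in place of $\tau$. The combination $v=(\si-1)Q_2$ is compact.

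\smallskip
{\it Step 2: a compact filling.} Let $B\subset SU(2)$ be the complement of a very small invariant open ball about $1$, and put
$$K=\{(x',x'')\in R^0\mid\Phi'(x')\in B\}/T^0\ \subset F^0 .$$
This compact set is invariant under $\si$, $\TT''$ and $\Ga$. It contains the cycle $v^0$.

The maps $\Phi'$ and $\Phi''$ are proper submersions over $B$, and $B$ contracts equivariantly to $-1$. So there is an equivariant retraction $r:(\Phi')^{-1}(B)\to(\Phi')^{-1}(-1)$ that is a diffeomorphism on each fiber of $\Phi'$. The map
\begin{align*}
\pi:K&\longrightarrow(\Phi')^{-1}(-1)/SO(3)\ \times\ (\Phi'')^{-1}(B)/T^0,\\
(x',x'')&\longmapsto([r(x')],[x'']),
\end{align*}
is a $\TT''$-equivariant oriented bundle with fiber $SO(3)$. The second factor of the base has the cohomology $H^*_{T^0}((\Phi'')^{-1}(-1))$, so $\TT''$ acts trivially on the homology of the base. By the Gysin sequence,
\begin{equation}\label{gysin}
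J''\cdot\ker\pi_*=0\qquad\text{and}\qquad(J'')^2\cdot H_*(K)=0 .
\end{equation}

Since $\si$ only conjugates $x'$, we have $\pi\si=\pi$, and so $\pi_*v^0=0$. By (\ref{gysin}), the combination $v'=(\phi_1-1)v$ has a compact filling $W'$ in $K$. We choose $W'$ once for all three groups.

\smallskip
{\it Step 3: moving the cycle into $X$.} The part of $z(v',W')$ in $E_\al$ lies over $K^\al$, the spread of $K$ over $P_2$. It defines a class in the homology of the pair $(E_\al,\partial_\al\bar X)|_{K^\al}$.

The cohomology of this pair is a free module over $H^*(K^\al)$. A basis is given by the Thom class of $N^-$ times the powers $e^i$, $0\le i<\operatorname{rank}N^+$, where $e\in H^2_T(pt)$ comes from a character that is nontrivial on $S_\al$. These basis elements are $\TT''$-invariant. The space $K^\al$ is finitely and equivariantly covered by the product of $K$ with a torus on which $\TT''$ acts trivially. So by (\ref{gysin}), the ideal $(J'')^2$ annihilates the homology of the pair. Put
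$$v_2=(\phi_3-1)(\phi_2-1)v',\qquad W_2=(\phi_3-1)(\phi_2-1)W' .$$
Then $z(v_2,W_2)$ is homologous to a compact cycle in $\bar X$, and hence to a compact cycle in $X$.

\smallskip
{\it Step 4: the other side.} Put $v_1=(\phi_4^{-1}-1)(\phi_5^{-1}-1)(\phi_6^{-1}-1)Q_1$. Perturb its terms admissibly, so that each forms a regular pair with each term of $v_2$. This does not change the classes of $v_1$ in $H_*^{BM}(F^0)$ and $H_*^{BM}(X)$, and both vanish by Lemma \ref{torelli}. Thus $v_1$ has a filling $W_1$, which we again choose once for all three groups. Also, the restriction of $z(v_1,W_1)$ to $X$ is null-homologous. Together with Step 3, this gives
$$z(v_1,W_1)\cdot z(v_2,W_2)=0 .$$
By Proposition \ref{linking}, $a_G(v_1,v_2)=\ka_G\xi$, with $\xi$ independent of $G$. The value of $\La$ we want is therefore
$$\sum_Gn_G\,a_G(v_1,v_2)=\xi\sum_Gn_G\ka_G=0.\qedhere$$
\end{proof}

It remains to deduce Theorem \ref{main}. We use three results about finite type invariants of homology spheres.
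\begin{enumerate}
\item[(a)] Over $\QQ$, the alternating sums of $\pm1$ surgeries on the sublinks of $k$-component boundary links in homology spheres span the term of index $3k$ in Ohtsuki's filtration \cite{ggp}.
\item[(b)] An invariant that vanishes on this term is a linear function of the parts of the LMO invariant of degree less than $k$ \cite{le}.
\item[(c)] Reversing orientation multiplies the part of degree $d$ by $(-1)^d$. The part of degree 2 takes values in a two-dimensional space \cite{lmo}.
\end{enumerate}

Consider a $\pm1$-framed boundary link with four components in $Y$. Join its disjoint Seifert surfaces by bands to form one surface with connected boundary. A neighborhood of this surface is a handlebody. Adding 1-handles on one side, we obtain a Heegaard surface containing all four Seifert surfaces. The surgeries become Dehn twists $\tau_0,\ldots,\tau_3$ about their boundaries.

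Take $\Si'$ to be the first Seifert surface, and stabilize so that $\Si''$ has genus at least 3. By Johnson's theorem \cite{johnson}, separating twists vanish in $H_1(\TT'';\QQ)\cong J''/(J'')^2$. So $\tau_i-1\in(J'')^2$ for $i=1,2,3$, and the alternating sum lies in $(J'')^6(\tau_0-1)$. Proposition \ref{vanish} shows that $\La$ vanishes on it.

By (a) and (b), $\La$ is a linear function of the LMO invariant in degrees at most 3. By Proposition \ref{invariance} it is unchanged by orientation reversal and vanishes on $S^3$. By (c), it lies in the two-dimensional space of linear functions of the degree 2 part. This space contains $\la^2$. It also contains $\la_2+3\la$, which is the coefficient of $(\log q)^2$ in the Ohtsuki series \cite{oh2}.

The table in the introduction shows that
$$\La_1=12\la_{Sp(2)}-30\la_{SU(3)}\qquad\text{and}\qquad\La_2=3\la_{G_2}-17\la_{SU(3)}$$
both satisfy $\sum n_G\ka_G=0$. The Ohtsuki series is multiplicative under connected sum, and for one orientation of $P$ it is $1-6(q-1)+45(q-1)^2-\cdots$ \cite{lz}. With Lemmas \ref{sum} and \ref{poincare}, this gives the following values.
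$$\begin{array}{c|cccc}
&\la^2&\la_2+3\la&\La_1&\La_2\\ \hline
P&1&42&-84&-66\\
P\#P&4&120&-384&-312
\end{array}$$
The first two columns are linearly independent, so an element of our two-dimensional space is determined by its values on $P$ and $P\#P$. Hence $\La_1=\la_2+3\la-126\la^2$ and $\La_2=\la_2+3\la-108\la^2$, which is (\ref{formula}). \qed

\end{document}
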